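\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ptrop}{Trop_{>0}}
\DeclareMathOperator{\nntrop}{Trop_{\geq 0}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
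\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Topological invariance of local tropicalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{local tropicalization} of holomorphic functions $f_1,\dotsc,f_n$ on a complex analytic germ records the values which the valuations of the local ring take on them. We prove that it is a topological invariant in every dimension: a homeomorphism of germs which respects the divisors of the $f_j$ preserves the local tropicalization and its multiplicities. No hypothesis of smoothness, non-degeneracy, finiteness or orientation is needed. It follows that the Newton polyhedron of a reduced function is determined by the topology of its zero set relative to the coordinate hyperplanes, and that integral dependence is a topological relation. For Newton non-degenerate germs, the homeomorphism also identifies the dual complexes of their toric resolutions. The proofs recover the Laplace transform of the tropicalization from the leading pole of a regularized integral, whose definition is purely topological.
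\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,0)$ be a reduced germ of complex analytic space and $f=(f_1,\dotsc,f_n)$ a sequence of elements of the maximal ideal $\mathfrak m$ of $\cO_{X,0}$. Valuations of this ring take their values in $\R\cup\{\infty\}$ and may be infinite on non-zero elements. Popescu-Pampu and Stepanov \cite{PS13} attach two sets to these data:
\begin{itemize}
\item the \emph{nonnegative tropicalization} $\nntrop(X,f)\subset[0,\infty]^n$, formed by the vectors $\nu(f)=(\nu(f_1),\dotsc,\nu(f_n))$ for all valuations $\nu\geq0$;
\item the \emph{positive tropicalization} $\ptrop(X,f)$, which is the closure in $(0,\infty]^n$ of the set of those $\nu(f)$ for which moreover $\nu>0$ on $\mathfrak m$.
\end{itemize}
For a germ embedded in $\C^n$, one takes the coordinates as the functions $f_j$.

It is shown in \cite{PS13} that these sets depend only on the ambient toroidal structure. They were proposed there as a way to understand the combinatorial invariants of singularities, such as those read from the dual graph of a resolution. In dimension two the dual graph is topological, by a theorem of Neumann:

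\begin{theorem}[\cite{Neu81}]\label{T:Neumann}
The oriented homeomorphism type of the link of a normal surface singularity determines the weighted dual graph of its minimal good resolution.
\end{theorem}

We want to know how much of this survives in higher dimension. The proof of Theorem \ref{T:Neumann} rests on the structure theory of $3$-manifolds, which is then unavailable. Moreover, according to the recent preprints \cite{OAI26}, the embedded topological type of a hypersurface does not even determine its multiplicity. We show that local tropicalization is nevertheless topological in all dimensions.

A homeomorphism of analytic germs respects irreducible components \cite[Lemma A.8]{GL83}. The points of the normalization are the local branches, so a homeomorphism lifts to a homeomorphism of normalizations. This gives a meaning to the next definition.

\begin{definition}\label{D:match}
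Let $X,X'$ be irreducible germs and $f,f'$ sequences of $n$ non-zero functions on them, vanishing at $0$. A homeomorphism $h\colon(X,0)\to(X',0)$ {\bf matches} $f$ with $f'$ if, for every $j$, its lift to the normalizations sends the zero set of $f_j$ onto that of $f'_j$, and $f_j$, $f'_j$ vanish to the same order along corresponding components.
\end{definition}

Our main result is the following. Tropical multiplicities are recalled in Definition \ref{D:mult}.

\begin{theorem}[The invariance theorem]\label{T:main}
If a homeomorphism $(X,0)\to(X',0)$ matches $f$ with $f'$, then:
\begin{enumerate}
\item $\nntrop(X,f)=\nntrop(X',f')$ and $\ptrop(X,f)=\ptrop(X',f')$;
\item the tropical multiplicities of $(X,f)$ and $(X',f')$ are equal.
\end{enumerate}
\end{theorem}

The singularities of $X$ are arbitrary, the map $f\colon X\to\C^n$ need not be finite, and the homeomorphism may reverse the orientation of some of the divisors. In particular, the tropicalization of the irreducible factors of a reduced function on $(\C^d,0)$ is an invariant of its embedded topological type. Here are three further consequences.

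\begin{corollary}\label{C:main}
Let $H$ be a homeomorphism of $(\C^n,0)$ which preserves each coordinate hyperplane.
\begin{enumerate}
\item If $H$ sends a reduced germ $X$ onto a reduced germ $X'$, then $X$ and $X'$ have the same local tropicalizations.
\item If $H$ sends the zero set of a reduced function $F$ onto that of a reduced function $F'$, then $F$ and $F'$ have the same Newton polyhedron, hence the same multiplicity.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{C:integral}
Suppose that a homeomorphism matches $(f_0,\dotsc,f_n)$ with $(f'_0,\dotsc,f'_n)$, and let $\theta>0$. An inequality $|f_0|\leq C\max_{j\geq1}|f_j|^\theta$ holds near $0$ on $X$ if and only if such an inequality holds for $f'$ on $X'$. In particular, $f_0$ is integral over the ideal $(f_1,\dotsc,f_n)$ if and only if $f'_0$ is integral over $(f'_1,\dotsc,f'_n)$.
\end{corollary}

For germs which are resolved by a toric morphism we recover the dual complex itself. This is an analog of Theorem \ref{T:Neumann}, relative to the coordinate divisors, in all dimensions and codimensions. The terminology is explained in Section \ref{S:dual}.

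\begin{theorem}\label{T:dual}
Let $X,X'\subset(\C^n,0)$ be irreducible Newton non-degenerate germs, contained in no coordinate hyperplane, and let $\Delta$ be a regular fan which resolves both. Every homeomorphism $(X,0)\to(X',0)$ which matches the coordinates induces a bijection between the compact strata of the two toric resolutions. This bijection preserves inclusions and the cone of $\Delta$ attached to each stratum.
\end{theorem}

The proofs follow this plan:
\begin{itemize}
\item Twist the constant sheaf on the complement of the divisors by a local system of rank one, whose monodromy $e^{-\eps s}$ is infinitesimally close to $1$.
\item Extend integration to twisted cohomology classes whose support meets the divisors. The result is a Laurent series in $\eps$, defined topologically.
\item Compute its pole on a resolution. As a function of $s$, the leading coefficient gives the Laplace transform of a positive measure carried by the tropicalization.
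\item Invert the transform. This is possible because a \emph{local} tropicalization lies in a pointed cone.
\end{itemize}

\medskip
A short summary opens every section. Earlier work is discussed in Section \ref{S:lit}, which ends with two questions left open here.

\section{Tropicalization on a resolution}\label{S:res}

In this section we describe the local tropicalization by the strata of a resolution. We then show that it is covered by the cones of the strata which are not contracted.
\medskip

Normalization does not change local tropicalizations \cite[Section 7]{PS13}. \emph{Unless the contrary is stated, $X$ is therefore normal, of dimension $d\geq1$, and the $f_j$ are non-zero.} We represent $X$ by its intersection with a small open ball and we set:
$$D:=\{f_1\cdots f_n=0\},\qquad U:=X\setminus D.$$
For $x\in X$, let $U_x$ be the intersection of $U$ with a small ball centered at $x$. By the local conic structure of analytic sets, $U_x$ has the homotopy type of a finite complex, independently of the radius. A function $G$ without zeros on $U$ defines a class $[G]\in H^1(U,\Z)$, the pull-back of the generator of $H^1(\C^*,\Z)$.

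A \emph{resolution} is a proper bimeromorphic map $\pi\colon Y\to X$ from a manifold, such that $E:=\pi^{-1}(D)$ is a divisor with simple normal crossings. Each component $E_i$ of $E$ has a \emph{meridian} $m_i\in H_1(U,\Z)$, the image of the boundary of a small transversal disc. It also has a non-zero vector of orders:
$$v_i:=(\mathrm{ord}_{E_i}f_j)_{j}=(\langle[f_j],m_i\rangle)_j\in\Z_{\geq0}^n.$$
If the $y_i$ are local equations of the components through a point of $Y$, then:
\begin{equation}\label{E:monomial}
f_j\circ\pi=\text{unit}\cdot\prod_i y_i^{v_{ij}}.
\end{equation}

\begin{definition}
A {\bf stratum} is a connected component $S$ of an intersection $\bigcap_{i\in I}E_i$, where $I=I(S)$ is non-empty. Its {\bf cone} is $\sigma_S:=\sum_{i\in I}\R_{\geq0}v_i$.
\end{definition}

After shrinking $X$, there are finitely many strata and all of them meet $\pi^{-1}(0)$.

By Hironaka's theorem \cite{Hir64}, some resolution is a composition of blowings-up of $\mathrm{Spec}\,\cO_{X,0}$ with centers above $\Sing X\cup\Sing D$. We may arrange that the preimage of this set is a divisor whose union with $E$ has simple normal crossings. That preimage is then the support of an effective divisor $A$ such that $-A$ is $\pi$-ample. All the components of $A$ are contracted by $\pi$, since $X$ is normal. We call such a resolution \emph{standard}.

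\begin{proposition}\label{P:cones}
Let $T$ be the union of the cones $\sigma_S$ of a standard resolution. Then $\nntrop(X,f)$ is the closure of $T$ in $[0,\infty]^n$, and:
$$\ptrop(X,f)=\nntrop(X,f)\cap(0,\infty]^n.$$
\end{proposition}

\begin{proof}
View $\pi$ as a projective morphism of schemes. Formula \eqref{E:monomial} holds in the local ring of each closed point of $\pi^{-1}(0)$. A valuation $\nu\geq0$ of $\cO_{X,0}$ extends to a nonnegative valuation of one of these rings. Indeed, one lifts the prime ideal $\nu^{-1}(\infty)$ to a point of the resolution, extends $\nu$ to a real valuation of its residue field, and applies the valuative criterion of properness. Hence $\nu(f)=\sum\nu(y_i)v_i$ lies in the closure of $T$.

Conversely, every stratum contains a point of $\pi^{-1}(0)$. Arbitrary weights in $[0,\infty]$ for the coordinates at this point define a monomial valuation. These valuations give the whole closure of $T$. Those with positive weights are positive on $\mathfrak m$, and they give a dense subset.
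\end{proof}

\begin{definition}\label{D:mult}
Let $p$ be a stratum of dimension zero of a resolution, whose $d$ vectors $v_i$ are independent. Let $\ind(p)$ be the index of the lattice they generate in its saturation. The {\bf tropical multiplicity} is the function:
$$\mult(w):=\sum_{p\,:\,w\in\sigma_p}\ind(p),$$
the sum being taken over such strata. It is considered up to changes on finitely many cones of dimension less than $d$.
\end{definition}

This is the local form of the formula of Sturmfels and Tevelev \cite{ST08}. We will prove Theorem \ref{T:main} (2) for arbitrary resolutions, so independence of the resolution is a special case of it.

The next result is a version of the negativity lemma \cite[Lemma 3.39]{KM98}.

\begin{lemma}\label{L:neg}
If $\alpha\in H^1(U,\R)$ is nonnegative on the meridians of the components of $D$, then it is nonnegative on all the meridians of every resolution.
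\end{lemma}

\begin{proof}
Take first a standard resolution, and let $B:=\sum\langle\alpha,m_i\rangle E_i$. The class of $B$ in $H^2(Y,Y\setminus E;\R)$ is the coboundary of $\pi^*\alpha$. Thus $B\cdot C=0$ for every compact curve $C\subset Y$. By hypothesis, $B+tA$ is effective for large $t$. Let $t\geq0$ be minimal with this property. If $t>0$, some component of $A$ has coefficient zero in $B+tA$. It contains a contracted curve $C$ which does not lie in the support of $B+tA$. Then $0\leq(B+tA)\cdot C=tA\cdot C<0$, which is absurd. So $B$ is effective.

A meridian of another resolution bounds a holomorphic disc in $X$ meeting $D$ only at its center. Lifting the disc to the standard resolution expresses this meridian as a nonnegative combination of the $m_i$.
\end{proof}

\begin{definition}
A stratum $S$ is {\bf visible} if the vectors $(v_i)_{i\in I(S)}$ are linearly independent and $\dim\pi(S)=\dim S$.
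\end{definition}

\begin{lemma}\label{L:visible}
For a standard resolution, $T$ is the union of the cones of the visible strata.
\end{lemma}

\begin{proof}
Call $w\in T\setminus\{0\}$ \emph{general} if all the cones $\sigma_S$ containing it span the same subspace $W$. Such points are dense in $T$: in a given open subset, take a general point of a cone of largest dimension meeting that subset. It is enough to show that a general $w$ lies in the cone of a visible stratum.

Let $a_i$ be the coefficient of $E_i$ in $A$. Among all the expressions:
$$w=\sum_{i\in I(S)}t_iv_i,\qquad t_i\geq0,\quad S\text{ a stratum},$$
choose one minimizing $\sum t_ia_i$. For fixed $S$ these expressions form a compact polytope, and the minimum is reached at a vertex. Discarding the vanishing $t_i$, we may assume that all $t_i>0$ and that $(v_i)_{i\in I(S)}$ is a basis of $W$. Let $\ell$ be the linear form on $W$ with $\ell(v_i)=a_i$ for $i\in I(S)$.

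Suppose that another component $E_j$ meets $S$. The cones of the strata in $S\cap E_j$ contain $w$, so $v_j=\sum_{i\in I(S)}c_iv_i$ for some $c_i\in\R$. For small $t>0$, we have the competing expression $w=tv_j+\sum(t_i-tc_i)v_i$. Minimality gives $a_j\geq\ell(v_j)$.

Assume that $\dim\pi(S)<\dim S$. Through a general point of $S$ there is then an irreducible contracted curve $C\subset S$. It lies in no component of $E\cup A$ except the $E_i$ with $i\in I(S)$. The divisors of the functions $f_l\circ\pi$ have degree zero on $C$, that is, $\sum_j(E_j\cdot C)v_j=0$. Summing over the components which meet $C$, we get:
$$A\cdot C\ \geq\ \sum_j a_j(E_j\cdot C)\ \geq\ \sum_j\ell(v_j)(E_j\cdot C)=0.$$
This contradicts the $\pi$-ampleness of $-A$. Thus $S$ is visible.
\end{proof}

\section{The regularized integral}\label{S:int}

Here we construct the topological object from which the tropicalization will be extracted, and we compute it on a disc. For the formalism of sheaves on locally compact spaces we refer to \cite{KS90}.
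\medskip

Set $\Lambda:=\R[[\eps]]$ and $\K:=\R((\eps))$. Let $\Omega$ be a reduced complex space of pure dimension $d$, and $j\colon V\hookrightarrow\Omega$ the complement of a hypersurface. For $s\in H^1(V,\R)$, let $L$ be the local system of free $\Lambda$-modules of rank one with monodromy $\gamma\mapsto e^{-\eps\langle s,\gamma\rangle}$. We fix an identification $L/\eps L=\R$, which induces one for the dual $L^\vee$. Consider the following complex of sheaves on $\Omega$:
$$\cP_s:=Rj_*L\otimes^{\mathbf L}_\Lambda Rj_*L^\vee.$$
Its restriction to $V$ is the constant sheaf $\Lambda$.

We call $s$ \emph{admissible} if the stalks of all the sheaves $R^qj_*L$ on $\Omega\setminus V$ are torsion modules. In this case $\cP_s\otimes\K=j_!\K$. Cohomology with compact supports commutes with filtered colimits, hence with the inversion of $\eps$. Therefore:
$$H_c^{2d}(\Omega,\cP_s)\otimes_\Lambda\K=H_c^{2d}(V,\K).$$

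\begin{definition}
For admissible $s$, the {\bf regularized integral}:
$$\int\colon H_c^{2d}(\Omega,\cP_s)\longrightarrow\K$$
is given by this identification, followed by evaluation on the fundamental class $[V]$ in Borel--Moore homology.
\end{definition}

It commutes with extension by zero from open subsets. It is also functorial. Let $\varphi\colon\Omega_1\to\Omega$ be a proper \emph{continuous} map between two such spaces, with $\varphi^{-1}(V)=V_1$ and $\varphi_*[V_1]=\deg\varphi\cdot[V]$. The base change morphisms for $Rj_*$ give a morphism $\varphi^{-1}\cP_s\to\cP_{\varphi^*s}$, which is the identity on $V_1$. Hence, if $s$ and $\varphi^*s$ are admissible:
\begin{equation}\label{E:funct}
\int\varphi^*\xi=\deg\varphi\cdot\int\xi.
\end{equation}

We return to $X$ and fix $x\in D$. Two kinds of classes will be used.

\begin{definition}
A class $s\in H^1(U_x,\R)$ is {\bf positive} if $s=\sum s_j[f_j]$ for positive integers $s_j$. It is {\bf generic} if it is injective on the lattice $N:=H_1(U_x,\Z)/\text{torsion}$.
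\end{definition}

Generic classes are dense in $H^1(U_x,\R)$.

\begin{lemma}\label{L:adm}
A positive or generic class is admissible near $x$. It vanishes on no meridian of a resolution, and its pull-back to the resolution is admissible.
\end{lemma}

\begin{proof}
Let $y\in D$ be near $x$. We must show that $H^*(U_y,L\otimes\K)=0$. If $s$ is positive, then $s=[G]$ for a function $G$ with zero set $D$. By L\^e's fibration theorem \cite{Le77}, $U_y$ is homotopy equivalent to a bundle over the circle whose projection represents $[G]$ and whose fiber has finite-dimensional cohomology. Since $e^{\eps}$ is transcendental over $\R$, neither it nor its inverse is an eigenvalue of the monodromy. The Wang sequence gives the vanishing.

For every $s$, the cohomology in question is obtained from one finite free complex over $\R[N]$, by the base change $\R[N]\to\K$, $\gamma\mapsto e^{-\eps\langle s,\gamma\rangle}$. We have just seen that one such base change is acyclic. By semicontinuity of ranks, the complex is acyclic over the field of fractions of $\R[N]$. For generic $s$ the map $\R[N]\to\K$ is injective, because distinct exponentials are linearly independent. So $s$ is admissible.

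The class $[f_1\cdots f_n]$ is positive on each meridian, which is therefore non-zero in $N$. This proves the second claim. On a resolution, the stalks along $E$ are thus cohomology groups of tori with non-trivial monodromy of rank one. They vanish over $\K$.
\end{proof}

\begin{lemma}\label{L:disc}
Let $\Omega$ be a disc with coordinate $y$, let $V=\Omega\setminus\{0\}$ and $\theta=d\arg(y)/2\pi$. Take $s=\lambda[\theta]$, with $\lambda\neq0$. The stalk of $\mathcal H^2(\cP_s)$ at $0$ is $(\Lambda/\eps)\cdot\theta\otimes\theta$. If $\xi\in H^2_c(\Omega,\cP_s)$ has germ $b\,\theta\otimes\theta$ at $0$, then:
$$\int\xi\in\frac{b}{\eps\lambda}+\Lambda.$$
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the graded sheaf of formal series in $\eps$ whose coefficients are smooth forms on $V$. The complexes $(j_*\mathcal A,\,d\pm\eps\lambda\theta\wedge)$ represent $Rj_*L$ and $Rj_*L^\vee$. Their cohomology at $0$ is $(\Lambda/\eps)\theta$, in degree one. They are flat over $\Lambda$, so their tensor product represents $\cP_s$. This gives the first claim. Denote the differential of the tensor product by $\nabla$. Its terms are soft, being modules over the smooth functions. On $V$, the exterior product $\wedge$ maps it to $(\mathcal A,d)$ and induces the identification $\cP_s|_V=\Lambda$.

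Represent $\xi$ by a closed section with compact support. After subtracting a coboundary, we may assume that it equals $b\,\theta\otimes\theta$ near $0$. Let $\chi$ be a function with compact support, equal to $1$ near $0$. Since $\nabla(1\otimes\theta)=\eps\lambda\,\theta\otimes\theta$, the section:
$$\zeta:=\eps\lambda\,\xi-b\,\nabla(\chi\otimes\theta)$$
has compact support in $V$. It represents the class $\eps\lambda\xi$. The form $\wedge\xi$ also has compact support in $V$, since $\theta\wedge\theta=0$. Therefore:
$$\eps\lambda\int\xi=\int_V\wedge\zeta=\eps\lambda\int_V\wedge\xi-b\int_Vd\chi\wedge\theta=\eps\lambda\int_V\wedge\xi+b,$$
and the last integral belongs to $\Lambda$.
\end{proof}

\section{The pole formula}\label{S:pole}

The aim of this section is to compute the leading pole of the regularized integral near a point of $D$. As a result, a certain rational function defined by a resolution is a topological invariant.
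\medskip

Fix any resolution $\pi$. Choose a finite complex analytic Whitney stratification of $X$. We call its connected strata \emph{pieces}, to distinguish them from the strata of $E$. We require that $\{0\}$, $D$ and all the sets $\pi(S)$ be unions of pieces. When $\dim\pi(S)=\dim S$, we also require that $S\to\pi(S)$ be an unramified covering above the pieces of dimension $\dim S$. Let $X_k$ be the union of the pieces of codimension $k$.

The pair $(X,D)$ is locally topologically trivial along each piece. For $x\in X_k$, the space $U_x$ is thus homotopy equivalent to a transversal slice, which is a Stein space of dimension $k$. By Hamm's theorem \cite{Ham83}, such a space has the homotopy type of a CW-complex of dimension at most $k$. Hence, for any local system of coefficients:
\begin{equation}\label{E:Hamm}
H^q(U_x)=0\quad\text{if } x\in X_k\text{ and }q>k.
\end{equation}
So $\cP_s$ has cohomology only in degrees $\leq2k$ along $X_k$, which is a manifold of real dimension $2d-2k$. Filtering by the sets $X_k$, we get for every open set $\Omega$ on which $\cP_s$ is defined:
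\begin{equation}\label{E:vanish}
H^q_c(\Omega,\cP_s)=0\quad\text{if }q>2d.
\end{equation}
The same argument applies to $(Y,E)$.

Fix now $x\in X_k\cap D$ and a small ball centered at $x$. Let $Z$ be the piece of $x$. A stratum $S$ which meets $\pi^{-1}(x)$ satisfies $\pi(S)\supset Z$, so $|I(S)|\leq k$. Let $P_x$ be the set of points of $\pi^{-1}(x)$ which lie on exactly $k$ components of $E$. It is finite. Above our ball, $E$ has no point on more than $k$ components, and its $k$-fold locus consists of disjoint sheets $(S_p)_{p\in P_x}$, each mapped isomorphically onto $Z$. To $p\in P_x$ we attach:
\begin{itemize}
\item the meridians $m_{p,1},\dotsc,m_{p,k}\in H_1(U_x,\Z)$ of the components through $p$, and their vectors of orders $v_{p,1},\dotsc,v_{p,k}$;
\item the class $\tau_p\in H_k(U_x,\Z)$ of the image of a small torus $|y_1|=\dots=|y_k|=r$ in a slice transversal to $S_p$ at $p$. It is defined up to sign.
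\end{itemize}

\begin{definition}
The {\bf pole tensor} at $x$ is the following rational function of $s\in H^1(U_x,\R)$, with values in $H_k(U_x,\R)^{\otimes2}$:
$$B_x(s):=\sum_{p\in P_x}\frac{\tau_p\otimes\tau_p}{\langle s,m_{p,1}\rangle\cdots\langle s,m_{p,k}\rangle}.$$
\end{definition}

\begin{example}
Take $X=\C^2$, $f=(z_1,z_2,z_1+z_2)$ and $s=\sum s_j[f_j]$. One blowing-up gives a resolution with three double points, and:
$$B_0(s)=\sum_{j=1}^3\frac{\tau_j\otimes\tau_j}{s_j(s_1+s_2+s_3)}.$$
The coefficients are the Laplace transforms of the three cones of the tropicalization, each spanned by $(1,1,1)$ and a vector of the canonical basis.
\end{example}

Let $\Omega$ be an open neighborhood of $x$ inside our ball, such that $Z_\Omega:=Z\cap\Omega$ is connected. We define the \emph{residue map} $\Res$ as the composition:
\begin{align*}
H_c^{2d}(\Omega,\cP_s)&\longrightarrow H_c^{2d}(Z_\Omega,\cP_s)=H_c^{2d-2k}(Z_\Omega,R^kj_*L\otimes R^kj_*L^\vee)\\
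&\longrightarrow H_c^{2d-2k}(Z_\Omega,R^kj_*\R\otimes R^kj_*\R)=H^k(U_x,\R)^{\otimes2}.
\end{align*}
The first arrow is restriction and the second is reduction modulo $\eps$. The last equality uses the orientation of $Z_\Omega$, along which $R^kj_*\R$ is constant.

\begin{theorem}[The pole formula]\label{T:pole}
Let $s\in H^1(U_x,\R)$ be positive or generic. Then:
\begin{enumerate}
\item the map $\Res$ is surjective;
\item for every $\xi\in H_c^{2d}(\Omega,\cP_s)$, one has $\eps^k\int\xi\in\Lambda$ and:
$$\eps^k\int\xi\equiv c\,\langle\Res\xi,B_x(s)\rangle\mod\eps,$$
where $c=\pm1$ depends only on $k$ and $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first arrow in the definition of $\Res$ is onto, by \eqref{E:vanish} applied to $\Omega\setminus Z$. By \eqref{E:Hamm}, the maps from $R^kj_*L$ and $R^kj_*L^\vee$ to $R^kj_*\R$ are onto along $Z$. The functor $H_c^{2d-2k}(Z_\Omega,\cdot)$ is right exact, so the second arrow is onto as well.

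We pass to (2). Let $O$ be an open subset of $\pi^{-1}(\Omega)$ and $\eta\in H_c^{2d}(O,\cP_{\pi^*s})$. As above, restrict $\eta$ to $S_p\cap O$ and reduce it modulo $\eps$. Then evaluate on the tensor square of the transversal torus and integrate over $S_p\cap O$. This gives a real number $r_p(\eta)$. We claim that $\eps^k\int\eta$ lies in $\Lambda$ and that:
\begin{equation}\label{E:snc}
\eps^k\int\eta\equiv c\sum_{p\in P_x}\frac{r_p(\eta)}{\langle s,m_{p,1}\rangle\cdots\langle s,m_{p,k}\rangle}\mod\eps.
\end{equation}

Both sides are additive and commute with extension by zero. By \eqref{E:vanish} on $Y$ and the Mayer--Vietoris sequence, $H_c^{2d}(O,\cP_{\pi^*s})$ is generated by the classes coming from the members of any open covering of $O$. We may therefore assume that $O$ is a polydisc in which $E=\{y_1\cdots y_l=0\}$, with $0\leq l\leq k$.

The local system, its direct image and $\cP_{\pi^*s}$ are then exterior tensor products over the $d$ discs. By the K\"unneth formula, $H_c^{2d}(O,\cP_{\pi^*s})$ is the tensor product of the groups $H_c^2$ of the factors. On a product of classes, the regularized integral is the product of the integrals. The first $l$ factors are described by Lemma \ref{L:disc}, and the other ones give ordinary integrals, with values in $\Lambda$. So the pole has order at most $l$. If $l<k$, both sides of \eqref{E:snc} vanish. If $l=k$, the polydisc meets exactly one sheet $S_p$, and the exponents $\lambda$ are the numbers $\langle s,m_{p,i}\rangle$. The product of the leading coefficients is then the right-hand side of \eqref{E:snc}. The sign $c$ comes from reordering the factors $\theta$. This proves the claim.

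Apply it to $O=\pi^{-1}(\Omega)$ and $\eta=\pi^*\xi$. We have $\int\eta=\int\xi$ by \eqref{E:funct}. Since $\pi$ maps $S_p\cap O$ isomorphically onto $Z_\Omega$, we also have $r_p(\eta)=\langle\Res\xi,\tau_p\otimes\tau_p\rangle$.
\end{proof}

Let $X'$, $f'$ be a second germ with functions. The objects attached to it are marked with a prime.

\begin{corollary}\label{C:tensor}
Let $x\in X_k\cap D$ and $x'\in X'_k\cap D'$. If $h\colon(X,D,Z,x)\to(X',D',Z',x')$ is a homeomorphism of germs, then:
$$h_*B_x(h^*s)=\pm B'_{x'}(s)$$
as rational functions of $s\in H^1(U'_{x'},\R)$.
\end{corollary}

\begin{proof}
Let $\Omega$ be a small ball centered at $x$ and $\Omega':=h(\Omega)$. Since $U\cap\Omega$ is irreducible, $h$ has degree $\pm1$. For generic $s$, the class $h^*s$ is generic, and $h^*$ preserves $\int$ up to this sign. It commutes with $\Res$ up to the degree of $h\colon Z_\Omega\to Z'_{\Omega'}$. Neither sign depends on $s$. Theorem \ref{T:pole} gives the identity for generic $s$, and these classes are dense.
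\end{proof}

\section{Conical measures}\label{S:meas}

In this section we explain how to pass from rational functions back to cones. The one delicate point is the treatment of signs, needed because a homeomorphism may reverse some meridians and preserve others.
\medskip

Let $u=(u_1,\dotsc,u_k)$ be independent vectors of a nonnegative orthant. Denote by $[u]$ the image of the Lebesgue measure of $\R_{\geq0}^k$ under $t\mapsto\sum t_iu_i$. Its Laplace transform is:
$$\int e^{-\langle z,w\rangle}\,d[u](w)=\frac1{\langle z,u_1\rangle\cdots\langle z,u_k\rangle},$$
for $z$ in the open orthant. For arbitrary vectors, we write $|u|$ for the Euclidean norm of $u_1\wedge\dots\wedge u_k$. The measure $[u]$ has density $1/|u|$ on the cone spanned by $u$.

\begin{definition}
A {\bf conical measure} of dimension $k$ is a finite linear combination of such measures $[u]$, with nonnegative coefficients.
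\end{definition}

By the injectivity of the Laplace transformation, a conical measure is determined by its transform, which we view as a rational function. More is true:

\begin{lemma}\label{L:sign}
Let $\mu,\mu'$ be conical measures of dimension $k$ on $\R_{\geq0}^n\times\R_{\geq0}^n$, with Laplace transforms $F,F'$. If $F(s,t)=\pm F'(s,-t)$, then $\mu=\mu'$.
\end{lemma}

\begin{proof}
We view vectors as linear functions of $z=(s,t)$. Let $\iota$ be the involution $(a,b)\mapsto(a,-b)$ of $\R^n\times\R^n$, acting also on rational functions. For a subspace $W$ of dimension $k$, let $F_W$ be the sum of the terms of $F$ whose vectors span $W$. For $z_0$ general in $W^\perp$, all the other terms tend to zero at $z+\lambda z_0$ when $\lambda\to\infty$, whereas $F_W$ is unchanged. Thus the hypothesis implies:
\begin{equation}\label{E:FW}
F_W=\pm\,\iota(F'_{\iota W}).
\end{equation}

Suppose that $F_W\neq0$, and write it in lowest terms as $P/Q$, with $P,Q\in\mathrm{Sym}(W)$. By \eqref{E:FW}, each linear factor of $Q$ is proportional both to a vector of the orthant and to a vector of its image under $\iota$. So it lies in $W_1:=W\cap(\R^n\times0)$ or in $W_2:=W\cap(0\times\R^n)$. Choose a decomposition $W=W_1\oplus W_2\oplus W_3$, and set $k_a:=\dim W_a$. It defines a $\Z^3$-grading of $\mathrm{Sym}(W)$, for which $Q$ is homogeneous of some degree $(q_1,q_2,0)$.

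In any basis of $W$, at least $k_a$ vectors have a non-zero component in $W_a$. Hence each term of $F_W$, and so $F_W$ itself, has degree at most $-k_a$ in the variables of $W_a$. The degree $(p_1,p_2,p_3)$ of a monomial of $P$ therefore satisfies:
$$p_1\leq q_1-k_1,\qquad p_2\leq q_2-k_2,\qquad 0\leq p_3\leq-k_3.$$
Moreover $p_1+p_2+p_3=q_1+q_2-k$. It follows that $k_3=0$ and that $F_W$ is bihomogeneous. Thus $\iota W=W$ and $\iota F_W=\pm F_W$. Now \eqref{E:FW} gives $F'_W=\pm F_W$, and the sign is $+$ because both functions are nonnegative on the open orthant.

By symmetry, $F_W=F'_W$ also when $F'_W\neq0$. Summing over $W$, we get $F=F'$.
\end{proof}

\section{The invariance theorem}\label{S:main}

We now prove Theorem \ref{T:main} and its corollaries. At the end of the section we extend its second part to continuous maps.
\medskip

Let $h$ match $f$ with $f'$. We choose the representatives so that $h$ is an open embedding of $X$ in $X'$. By the conic structure, $h\colon U\to U'$ is a homotopy equivalence. We use $h$ to identify homology and cohomology groups. The resolutions are arbitrary for the moment.

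\begin{definition}
The {\bf tropical measure} at $x\in X_k\cap D$ is the conical measure:
$$\mu_x:=\sum_{p\in P_x}|v_p|^2\,[v_p]$$
on $\R^n_{\geq0}$, where $v_p=(v_{p,1},\dotsc,v_{p,k})$ and the terms with $|v_p|=0$ are omitted.
\end{definition}

\begin{proposition}\label{P:compare}
Let $x\in X_k\cap D$. Suppose that $x':=h(x)$ lies in $X'_k$ and that $h$ sends the germ at $x$ of the piece $Z$ onto the germ at $x'$ of the piece $Z'$. Then:
\begin{enumerate}
\item $\mu_x=\mu'_{x'}$;
\item if all the systems $v_p$ and $v'_{p'}$ are linearly independent, then for every $\omega\in H^k(U_x,\R)$:
$$\sum_{p\in P_x}\langle\omega,\tau_p\rangle^2\,[v_p]=\sum_{p'\in P'_{x'}}\langle\omega,\tau_{p'}\rangle^2\,[v'_{p'}].$$
\end{enumerate}
\end{proposition}

\begin{proof}
Each component of $D$ contains a point $y$ such that $X,D$ are smooth at $y$ and $X',D'$ are smooth at $h(y)$. There $H_1(U_y,\Z)=\Z$. So the meridians of this component and of its image satisfy $m=e\,m'$, with $e=\pm1$. Since $h$ matches $f$ with $f'$, the numbers $\langle[f_j],m\rangle$ and $\langle[f'_j],m'\rangle$ have a common value $n_j\geq0$. Introduce the classes:
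$$\alpha_j^\pm:=\tfrac12([f_j]\pm[f'_j])\in H^1(U,\R).$$
They satisfy:
$$\langle\alpha_j^\pm,m\rangle=\langle\pm\alpha_j^\pm,m'\rangle=\tfrac12(1\pm e)\,n_j\geq0.$$
By Lemma \ref{L:neg}, for all the meridians $m_i$, $m'_i$ of the two resolutions, the vectors:
$$u_i:=(\langle\alpha^+,m_i\rangle,\langle\alpha^-,m_i\rangle),\qquad u'_i:=(\langle\alpha^+,m'_i\rangle,-\langle\alpha^-,m'_i\rangle)$$
lie in $\R_{\geq0}^n\times\R_{\geq0}^n$. The sum map $\kappa(a,b):=a+b$ sends them to $v_i$ and $v'_i$. In particular, they are non-zero.

Evaluate the identity of Corollary \ref{C:tensor} on $\omega\otimes\omega$, and restrict it to the classes $\sum(s_j\alpha_j^++t_j\alpha_j^-)$. We get:
$$\sum_p\frac{\langle\omega,\tau_p\rangle^2}{\prod_i\langle(s,t),u_{p,i}\rangle}=\pm\sum_{p'}\frac{\langle\omega,\tau_{p'}\rangle^2}{\prod_i\langle(s,-t),u'_{p',i}\rangle}.$$
Suppose that the numerators vanish whenever the system $u_p$ or $u'_{p'}$ is dependent. Then Lemma \ref{L:sign} gives:
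\begin{equation}\label{E:lifted}
\sum_p\langle\omega,\tau_p\rangle^2\,[u_p]=\sum_{p'}\langle\omega,\tau_{p'}\rangle^2\,[u'_{p'}].
\end{equation}
In the situation of (2) no system is dependent, and we conclude by taking images under $\kappa$.

To prove (1), let $\omega$ be a cup product of $k$ of the $2n$ classes $\alpha_j^\pm$. Up to sign, $\langle\omega,\tau_p\rangle$ is the corresponding minor of $u_p$, and similarly for $p'$. So \eqref{E:lifted} holds. Summing over all these products, we obtain:
$$\sum_p|u_p|^2\,[u_p]=\sum_{p'}|u'_{p'}|^2\,[u'_{p'}].$$
Distinct subspaces of dimension $k$ meet in negligible sets, so this equality holds separately for the terms spanning a given subspace $W$. The ratio $|\kappa(u)|^2/|u|^2$ is the same for all bases $u$ of $W$. Multiply by this ratio, take images under $\kappa$ and sum over $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume that $X$ and $X'$ are normal. Proposition \ref{P:compare} applies to $x=0$ and $k=d$, and gives $\mu_0=\mu'_0$. The set $P_0$ consists of all the strata of dimension zero. If $v_p$ is a basis of $W$, then $|v_p|^2[v_p]$ has density:
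$$|v_p|=\ind(p)\cdot\mathrm{covol}(W\cap\Z^n)$$
on $\sigma_p$. So the density of $\mu_0$ on $W$ is $\mathrm{covol}(W\cap\Z^n)\cdot\mult$. This proves (2).

For (1), take standard resolutions. By Proposition \ref{P:cones}, Lemma \ref{L:visible} and symmetry, it suffices to show that $\sigma_S\subset T'$ for each visible stratum $S$. Let $k=|I(S)|$, and let $Z\subset\pi(S)$ be a piece of dimension $d-k$.

Above every $x\in Z$ there is a point $p\in P_x\cap S$. As $v_p$ is independent, some cup product of classes $[f_j]$ is non-zero on $\tau_p$. Hence $H^k(U'_{h(x)},\R)=H^k(U_x,\R)\neq0$. By \eqref{E:Hamm}:
$$h(Z)\subset\bigcup_{l\geq k}X'_l.$$
The manifold $h(Z)$ has real dimension $2d-2k$, so it is not contained in $\bigcup_{l>k}X'_l$, whose topological dimension is smaller. Choose $x\in Z$ with $x'=h(x)\in X'_k$. Near $x'$, the set $\bigcup_{l\geq k}X'_l$ is the piece $Z'$ of $x'$. By invariance of domain, $h$ sends the germ of $Z$ onto that of $Z'$.

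Proposition \ref{P:compare} now gives $\mu_x=\mu'_{x'}$. The support of $\mu_x$ contains $\sigma_S$, and the support of $\mu'_{x'}$ is contained in $T'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
(1) The tropicalizations of a germ are the unions of those of its irreducible components \cite[Section 5]{PS13}. So we may assume $X$ and $X'$ irreducible, of positive dimension. They lie in the same coordinate hyperplanes. The corresponding coordinates always have value $\infty$, and we omit them.

For another coordinate $z_j$, the class $[z_j]$ generates the first cohomology group of the complement of $\{z_j=0\}$ in a ball. Thus $H^*[z_j]=\pm[z_j]$. On the normalizations, the orders of $z_j$ are the values of this class on meridians, and meridians correspond up to sign. Being nonnegative, corresponding orders are equal. So $H$ matches the coordinates.

(2) On $X=X'=\C^n$, the map $H$ matches $(z_1,\dotsc,z_n,F)$ with $(z_1,\dotsc,z_n,F')$. Let $\ell$ be the support function of the Newton polyhedron of $F$, that is, $\ell(w)$ is the least $w$-weight of a monomial of $F$. The function $F$ belongs to the ideal generated by finitely many of its monomials. So a valuation $\nu\geq0$ with $\nu(z)=w\in\R_{>0}^n$ satisfies $\nu(F)\geq\ell(w)$, with equality for the monomial valuation. Therefore:
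$$\ell(w)=\min\{r\mid(w,r)\in\nntrop(\C^n,(z,F))\},$$
and $F$, $F'$ have the same support function.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:integral}]
Pass to the normalization and take a standard resolution. Set $\Log f:=(-\log|f_j|)_j$. By \eqref{E:monomial}, near each point of the compact set $\pi^{-1}(0)$:
\begin{equation}\label{E:Log}
\Log f\circ\pi=\sum_i(-\log|y_i|)\,v_i+O(1).
\end{equation}
So the inequality holds for some $C$ if and only if $w_0\geq\theta\min_{j\geq1}w_j$ for all $w\in T$. By Theorem \ref{T:main}, $T=T'$. For $\theta=1$, the inequality characterizes integral dependence \cite[Th\'eor\`eme 2.1]{LT08}.
\end{proof}

\begin{remark}\label{R:open}
The homeomorphism must extend across the divisors. On $\C^2$, take $f=(z_1,z_2)$ and $f'=(z_1,z_1z_2)$. Some homeomorphism of $U\simeq(S^1)^2\times\R^2$ carries the classes $[f_j]$ to the classes $[f'_j]$. But $T$ is the whole quadrant, whereas $T'$ is spanned by $(1,1)$ and $(0,1)$.
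\end{remark}

Consider finally a continuous germ $h\colon(X,0)\to(X',0)$ between normal germs of dimension $d$, with $h^{-1}(0)=\{0\}$ and $h^{-1}(D')=D$. It restricts to a proper map from a small neighborhood $\Omega$ of $0$ to a small ball $\Omega'$. As $U'\cap\Omega'$ is irreducible, this map has a degree. The push-forward formula of \cite{ST08}, which concerns algebraic maps, has the following counterpart.

\begin{theorem}\label{T:cont}
If moreover $h^*[f'_j]=[f_j]$ for all $j$, then $\mult=\deg h\cdot\mult'$.
\end{theorem}

\begin{proof}
Take a positive class $s'=\sum s_j[f'_j]$. Its pull-back $s=\sum s_j[f_j]$ is positive. Let $\omega_J$ and $\omega'_J$ be the cup products of $d$ of the classes $[f_j]$ and $[f'_j]$. By Theorem \ref{T:pole} at the origin, there is a class $\xi'$ with $\Res\xi'=\sum_J\omega'_J\otimes\omega'_J$. Then $\Res h^*\xi'=\sum_J\omega_J\otimes\omega_J$. The pairing of this last tensor with $B_0(s)$ is the Laplace transform of $\mu_0$ at $(s_j)$. By \eqref{E:funct} and the pole formula, the transforms of $\mu_0$ and $\deg h\cdot\mu'_0$ agree at all positive integral points. Being rational functions, they are equal.
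\end{proof}

\section{Dual complexes of non-degenerate germs}\label{S:dual}

This section contains the proof of Theorem \ref{T:dual}. Proposition \ref{P:compare} only provides sums of squares of the classes $\tau_p$. We use Morse theory to recover the classes themselves, and then the way in which the strata meet.
\medskip

Let $X\subset(\C^n,0)$ be irreducible of dimension $d$, contained in no coordinate hyperplane, and let $f=(z_1,\dotsc,z_n)$. A regular fan $\Delta$ with support $\R_{\geq0}^n$ defines a toric modification of $\C^n$, with orbits $O_\sigma$ for $\sigma\in\Delta$. Let $Y$ be the strict transform of $X$.

\begin{definition}
The fan $\Delta$ {\bf resolves} $X$ if, above a neighborhood of $0$, the space $Y$ is smooth and transversal to all the orbits. The germ $X$ is {\bf Newton non-degenerate} if such a fan exists.
\end{definition}

This includes the irreducible germs defined by non-degenerate systems in the sense of Kouchnirenko and Khovanskii \cite[Theorem III.3.4]{Oka97}, for instance those of splice type \cite{CPS24}. Transversality means that the action map from $(\C^*)^n\times Y$ to the toric variety is a submersion. This property is stable under base change, so every regular refinement of $\Delta$ also resolves $X$. Two non-degenerate germs are therefore resolved by a common fan.

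If $\Delta$ resolves $X$, then $Y$ is a resolution of the normalization of $X$, and $U=Y\setminus E$. The strata with cone $\sigma$ are the connected components of $Y\cap\overline{O}_\sigma$. Their vectors $v_i$ are the primitive generators of $\sigma$. Such a stratum lies above $0$ if and only if $\sigma$ meets $\R_{>0}^n$. We then call the cone \emph{interior} and the stratum \emph{compact}. The strata of dimension zero will be called \emph{corners}.

\begin{lemma}\label{L:tube}
Let $S_1,\dotsc,S_r$ be the strata with a given interior cone $\sigma$, and let $N_1,\dotsc,N_r\subset Y$ be disjoint open neighborhoods of them. There is a compact set $K\subset U\cap\bigcup N_l$ such that:
\begin{enumerate}
\item $H_d(K,\Z)\to H_d(U,\Z)$ is injective, with torsion-free cokernel;
\item for each corner $p\in S_l$, the set $K\cap N_l$ contains a torus $\{|y_i|=r_i\}$ representing $\tau_p$, as close to $p$ as desired.
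\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be the radius of the ball of $\C^n$ defining $X$, and choose $w$ in the relative interior of $\sigma$. For $t>0$, the function:
$$\psi_t(z):=\|\Log z-tw\|^2-\log(1-\|z\|^2/\rho^2)$$
is a strictly plurisubharmonic exhaustion of the manifold $U$. Let $K_t:=\{\psi_t\leq c_t\}$, where $c_t\in[t,t+1]$ is a regular value. After a small perturbation, the critical points outside $K_t$ are non-degenerate, and they have index at most $d$ \cite{AF59}. Up to homotopy, $U$ is thus obtained from $K_t$ by attaching cells of dimension at most $d$. So $H_{d+1}(U,K_t;\Z)=0$ and $H_d(U,K_t;\Z)$ is free. This gives (1) for all $t$.

Consider points $z_t\in K_t$ with $t\to\infty$. Then $(\Log z_t)/t\to w$, and in particular $z_t\to0$. A subsequence converges in $Y$, to a point of some orbit $O_{\sigma'}$. By \eqref{E:Log} we have $w\in\sigma'$, so $\sigma$ is a face of $\sigma'$ and the limit lies in $\bigcup S_l$. Hence $K_t\subset\bigcup N_l$ for large $t$.

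If $p\in S_l$ is a corner, write $w=\sum b_iv_{p,i}$ with $b_i\geq0$. The torus defined by $-\log|y_i|=tb_i+t^{1/4}$ tends to $p$. By \eqref{E:Log}, $\psi_t=O(t^{1/2})$ on it. So it lies in $K_t$ for large $t$.
\end{proof}

For an interior cone $\sigma$, let $P(\sigma)$ be the set of corners whose cone contains $\sigma$. These are the corners lying on $Y\cap\overline O_\sigma$. The group $H_d(U,\Z)$ is torsion-free, as $U$ is a Stein manifold of dimension $d$.

\begin{lemma}\label{L:relations}
Let $\sigma$ be an interior cone.
\begin{enumerate}
\item If $\dim\sigma=d$, then $(\tau_p)_{p\in P(\sigma)}$ is a basis of a saturated sublattice of $H_d(U,\Z)$.
\item If $\dim\sigma=d-1$, then the minimal linearly dependent subfamilies of $(\tau_p)_{p\in P(\sigma)}$ are indexed by the sets of corners of the strata with cone $\sigma$.
\item Every compact stratum $S$ contains a corner. Any two of its corners are joined by a chain of strata of dimension one contained in $S$.
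\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (3), by induction on $\dim S$. Let $\sigma=\sigma_S$. The manifold $S$ is a connected algebraic subvariety of the complete variety $\overline O_\sigma$, and $S^\circ:=S\cap O_\sigma$ is affine. So $S\setminus S^\circ$ is non-empty if $\dim S\geq1$, and it is connected if $\dim S\geq2$ \cite[Corollary II.6.2]{Har70}. This settles the cases $\dim S\leq1$. In the other cases, the irreducible components of $S\setminus S^\circ$ are strata, and two of them which meet have a stratum in common, hence a corner. The induction hypothesis gives the conclusion.

For (1), apply Lemma \ref{L:tube} with polydiscs $N_p$ around the corners. The torus at $p$ is a deformation retract of $N_p\setminus E$. So its class generates an infinite cyclic direct summand of $H_d(K\cap N_p,\Z)$. As $K$ is the disjoint union of the sets $K\cap N_p$, the tori form a basis of a direct summand of $H_d(K,\Z)$. We conclude by Lemma \ref{L:tube} (1).

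In case (2), the strata $S_l$ are compact curves. Choose tubular neighborhoods $N_l$ such that $N_l\setminus E$ is homotopy equivalent to a principal $(S^1)^{d-1}$-bundle over $S_l^\circ$. This bundle is trivial, because $S_l^\circ$ is an open Riemann surface. So $H_d(N_l\setminus E)=H_1(S_l^\circ)$, and the torus at a corner corresponds to a loop around that puncture. These loops satisfy exactly one linear relation, which involves all of them. It remains true in $U$. Conversely, a relation between the $(\tau_p)_{p\in P(\sigma)}$ in $U$ holds in $K$ by Lemma \ref{L:tube}, hence in the disjoint union of the $N_l\setminus E$. So it is a combination of the previous relations, whose supports are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dual}]
Apply Proposition \ref{P:compare} (2) at the origin to the two toric resolutions. Distinct $d$-dimensional cones of $\Delta$ have disjoint relative interiors. So, for each such cone $\sigma$:
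$$\sum_{p\in P(\sigma)}\tau_p\otimes\tau_p=\sum_{p'\in P'(\sigma)}\tau_{p'}\otimes\tau_{p'}.$$
This symmetric tensor determines the real vector space spanned by the $\tau_p$. Since they are independent, it also determines the Euclidean structure on that space for which they are orthonormal. By Lemma \ref{L:relations} (1), the vectors $\pm\tau_p$ are exactly the integral classes of length one in this space. The same holds for the $\pm\tau_{p'}$. We get a unique bijection $p\mapsto p'$ between corners which preserves cones and satisfies $h_*\tau_p=\pm\tau_{p'}$.

By Lemma \ref{L:relations} (2), it sends the set of corners of each compact stratum of dimension one onto that of a stratum with the same cone. Let now $\sigma$ be any interior cone. Consider on $P(\sigma)$ the equivalence relation generated by lying on a common stratum of dimension one whose cone contains $\sigma$. It is preserved by the bijection. By Lemma \ref{L:relations} (3), its classes are the sets of corners of the strata with cone $\sigma$. This extends the bijection to all compact strata.

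Finally, $S_1\subset S_2$ if and only if $\sigma_{S_2}\subset\sigma_{S_1}$ and the two strata have a corner in common. So inclusions are preserved.
\end{proof}

\begin{remark}
When the exceptional fibers are divisors, their components are the compact strata of codimension one. Their dual complexes are thus isomorphic. The intersection numbers $E_i\cdot S$, for compact strata $S$ of dimension one and $i\in I(S)$, are preserved too, because they are determined by the relation $\sum_j(E_j\cdot S)v_j=0$. For $d=2$, they are the self-intersections which weight the dual graph.
\end{remark}

\section{Comparison with earlier work}\label{S:lit}

We indicate here the closest results that we know and the origin of the ideas we have borrowed. Two problems follow.
\medskip

Local tropicalization and its invariance under changes of toroidal coordinates come from \cite{PS13}; see also the survey \cite{PS25}. Descriptions such as Proposition \ref{P:cones} are standard in tropical geometry.

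For surfaces, the relation with topology is well understood through the work of Neumann \cite{Neu81} and of Eisenbud and Neumann \cite{EN85}. L\^e, Maugendre and Weber \cite{LMW01} gave a topological description of the Hironaka quotients of a finite map from a normal surface to the plane. Cueto, Popescu-Pampu and Stepanov \cite{CPS24} showed that the local tropicalization of a singularity of splice type is the cone over its splice diagram. Theorems \ref{T:main} and \ref{T:dual} are of interest mainly for $d\geq3$.

In higher dimension, Gau \cite{Gau88} proved the topological invariance of the normalized characteristic exponents of irreducible quasi-ordinary hypersurfaces. For general germs, the zeta function formula of A'Campo \cite{AC75}, extended to several functions by Sabbah \cite{Sab90}, recovers topologically those vectors $v_i$ whose total Euler characteristic weight is non-zero. It does not say which of them span cones. Stepanov \cite{Ste06} showed that the homotopy type of the dual complex of an isolated singularity does not depend on the resolution, which makes it an analytic invariant. We know of no earlier proof, for general germs of dimension at least three, of the topological invariance of the tropicalization, of the Newton polyhedron or of integral dependence.

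Sums over normal crossing points with products of exponents in the denominators go back to the twisted intersection theory of Cho and Matsumoto \cite{CM95}, \cite{Mat98}. Lemma \ref{L:disc} is a formal version of their computation in one variable. For complements of hyperplane arrangements, Lam \cite{Lam24} recognized these sums as Laplace transforms of parts of the Bergman fan. Those pairings are defined on the cohomology with generically twisted coefficients, which vanishes for a germ by Lemma \ref{L:adm}. The regularized integral replaces them, and the lower-dimensional cones are reached through Lemma \ref{L:visible}.

The splitting of a rational function according to subspaces, used in Lemma \ref{L:sign}, appears in the work of Brion and Vergne \cite{BV99}. Lemma \ref{L:tube} (1) is an instance of the theorem of Andreotti and Narasimhan \cite{AN62} on Runge pairs.

\medskip
Theorem \ref{T:Neumann} also recovers the genera of the exceptional curves, and we have proved nothing of this kind. Hence the first problem.

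\begin{problem}
Does the bijection of Theorem \ref{T:dual} preserve the Euler characteristics of the strata?
\end{problem}

The map $f'$ in Remark \ref{R:open} is not finite, which leaves room for the second.

\begin{problem}
Suppose that $f$ and $f'$ are finite maps. Does a homeomorphism $U\to U'$ carrying the classes $[f_j]$ to the classes $[f'_j]$ force the local tropicalizations to be equal?
\end{problem}

\end{document}
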